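# Integer-valued Casson invariants in every rank, and their growth under Dehn surgery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an integer-valued Casson invariant τ_G(Y) for every compact simply connected Lie group G and every closed oriented 3-manifold Y. For every knot K in a homology sphere, we prove that the SU(n) invariant of 1/k surgery is A_n(K)k^{n−1} + O(|k|^{n−2}). The coefficient A_n is a nonzero universal polynomial in the Conway coefficients of K.

## 1. Introduction

### Previous results

Casson's invariant counts irreducible SU(2) representations of the fundamental group of a homology sphere. It is linear in k under 1/k surgery [AM]. For larger groups the count depends on the perturbation, and it must be corrected by contributions from the reducibles.

* Boden and Herald [BH] defined a real-valued SU(3) invariant of homology spheres. Boden, Herald and Kirk [BHK1] defined an integer-valued one, τ. Another variant is in [CLM2].
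* Cappell, Lee and Miller [CLM1] announced a program for general groups and manifolds. Curtis [Cu] carried it out for SO(3), U(2), Spin(4) and SO(4). Boyer and Nicas [BoN] obtain integers by discarding the components that approach reducibles.
* Bai and Zhang [BZ] constructed SU(n) invariants of homology spheres for all n, with complex weights involving Chern–Simons values. They left open the existence of invariants with values in ℤ or ℤConj(G), and suggested that the method of [BHK1] might give them.
* Bai [Bai, §1] proposed that SU(n) Casson invariants of 1/k surgeries grow like k^{n−1}. His evidence for n = 3 is the quadratic formula for τ of surgeries on torus knots [BHK2]. I know of no result for general knots when n ≥ 3.

### New results

Let G be compact, connected and simply connected, and let Γ = G/Z(G). A representation is *irreducible* if its stabilizer in Γ is trivial. Let U(Γ) ⊂ ℤConj(G) be the free abelian group on the conjugacy classes of closed subgroups H ⊂ Γ, with basis written [Γ/H].

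**Theorem A.** There is an invariant Λ_G(Y) ∈ U(Γ) of closed connected oriented 3-manifolds. Its coefficient τ_G(Y) ∈ ℤ at [Γ/1] has these properties.

1. For every small nondegenerate perturbation, τ_G is the signed count of irreducible orbits plus an integer weight for each reducible orbit. The weights are defined from equivariant Maslov indices.
2. If the unperturbed representation space is nondegenerate, τ_G is the signed count of its irreducible orbits.
3. On homology spheres, τ_{SU(2)} is twice Casson's invariant, up to sign convention, and τ_{SU(3)} is the invariant τ of [BHK1].

To state the surgery formula, take G = SU(n) and give its maximal torus T volume one. Delete from the open Weyl alcove all ξ for which some proper nonempty subset of the eigenvalues of exp ξ has product 1. The components of what remains are the *chambers*.

Let F be a surface with one boundary circle and b₁(F) = g. For ξ in a chamber C, put

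M_ξ = {a ∈ Hom(π₁F, G) : a(∂F) = exp ξ}/T.

This is a closed manifold. We use the following theorem of Boden and Nicas [BN], which builds on [AB, Fr].

**(L)** *There is a homogeneous rational polynomial Q_C(c₀, c₂, …, c_{2n−2}) of degree n−1, independent of g, with the following property. Let a diffeomorphism of F rel boundary act on H₁(F) by Φ, and write*

D(t) = t^{−g/2} det(t − Φ) = Σ c_{2i}(t^{1/2} − t^{−1/2})^{2i}.

*Then its Lefschetz number on M_ξ is Q_C(c₀, …, c_{2n−2}).*

Define P_n = n Σ_C vol(C) Q_C.

**Theorem B.** Let K be a knot in a homology sphere, with Conway polynomial 1 + c₂z² + c₄z⁴ + ⋯. Let Y_k be the result of 1/k surgery.

1. For every G, τ_G(Y_k) = O(|k|^{rank G}).
2. There is a sign κ_n, depending only on n, such that

   τ_{SU(n)}(Y_k) = κ_n P_n(1, c₂, …, c_{2n−2}) k^{n−1} + O(|k|^{n−2}).

3. The polynomial P_n(1, ·) is nonzero. Hence, for every n, the growth rate k^{n−1} is attained by knots in S³.
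4. For the invariant of [BHK1], τ(Y_k) = (6c₄ + 3c₂²)k² + O(|k|).

Theorem A answers the question of Bai and Zhang. Theorem B proves Bai's growth prediction for the integer-valued invariants. The idea that the leading coefficient in (4) should be Frohman's SU(3) knot invariant is, to my knowledge, due to Boden, Herald and Kirk. We do not claim an exact surgery formula, or any statement about the complex-valued normalizations of [BZ].

### Method

The key idea of [BHK1] is to measure spectral flow from its extreme values on each component of the reducible locus. We do this for every stabilizer and every irreducible representation of it. The Euler ring of tom Dieck then determines all the weights.

This normalization also drives Theorem B. Using a theorem on atypical intersections in tori, we show that the weights stay bounded as k → ∞. The reducibles then contribute only to the error term.

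## 2. Preliminaries

### 2.1 The Euler ring

Let H be a compact Lie group. A finite H-complex has a class χ_H in U(H), to which each cell H/J × D^d contributes (−1)^d[H/J]. Cartesian product makes U(H) a ring [tD, IV.1]. Restriction is a ring homomorphism, and

v·[H/J] = ind_J^H(v|_J).  (1)

For a real representation V, put s(V) = χ_H(S^V) − 1. Then s(V ⊕ W) = s(V)s(W), and the coefficient of [H/H] in s(V) is ±1. By (1), multiplication by s(V) sends [H/J] to ±[H/J] plus terms with smaller subgroups. Closed subgroups satisfy the descending chain condition, so s(V) is a unit. Thus s extends to a homomorphism RO(H) → U(H)^× that commutes with restriction.

Let f be an invariant function on an open ball in a representation of H. Suppose it has finitely many critical orbits, all nondegenerate. Write V_y for the negative eigenspace of the Hessian at y, and set

deg f = Σ_{[y]} ind_{H_y}^H s(V_y).

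This is Gęba's equivariant gradient degree [Gę]. We use its basic invariance property.

**(D)** *If df = df′ outside a compact set, then deg f = deg f′.*

### 2.2 Maslov indices

Let ℓ₁, ℓ₂ be invariant Lagrangians in a symplectic representation of H. Choose an invariant Lagrangian complementary to both. Then ℓ₂ is a graph v ↦ ṽ over ℓ₁, and q(v, v′) = ω(v, ṽ′) is a symmetric form with kernel ℓ₁ ∩ ℓ₂.

For a path of such pairs, subdivide it so that a complement can be chosen continuously on each piece. Add the changes in the class of the negative eigenspace of q over the pieces. The result is the Maslov index μ ∈ RO(H). On each isotypic summand it is the usual Maslov index, so it is additive and invariant under homotopy rel endpoints.

If ℓ₁ and ℓ₂ are oriented, let σ = ±1 be the sign of the pairing ω between ℓ₁/(ℓ₁∩ℓ₂) and ℓ₂/(ℓ₁∩ℓ₂). It does not depend on how ℓ₁ ∩ ℓ₂ is oriented. Along a path, σ changes by (−1)^{dim μ}.

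### 2.3 Heegaard splittings

Let Y = Y¹ ∪_Σ Y² be a Heegaard splitting of genus g ≥ 3, and put X = Hom(π₁Σ, G) ⊂ G^{2g}. A neighbourhood M of X in G^{2g} is the extended moduli space of Huebschmann and Jeffrey [Hu, J1, J2]; see also [Bai, §3]. It carries a Γ-invariant real-analytic symplectic form ω, natural under oriented diffeomorphisms of the based surface. The submanifolds L_i = Hom(π₁Y^i, G) ≅ G^g are Lagrangian, and

R = L₁ ∩ L₂ = Hom(π₁Y, G).

We use three standard facts. The first two follow from the explicit formula for ω.

**(M1)** At x ∈ X, the tangent space T_xM is the space of cocycles of the free group of rank 2g with values in 𝔤_x. The form ω is the antisymmetrized cup product, evaluated on a fixed 2-chain. The same formula attaches a symplectic space to any orthogonal representation of π₁Σ, compatibly with direct sums.

**(M2)** Under stabilization, y ↦ (y, 1, 1) is a symplectic embedding with normal space 𝔤 ⊕ 𝔤. On M × G × 1 and on M × 1 × G, the new form restricts to the pullback of ω.

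**(M3)** For G = SU(N), the class [ω] spans H²(X; ℝ). Indeed, H²(X) = H²_G(X) is spanned by the one Atiyah–Bott generator of degree two [AB, Rå], and ω represents that generator [J2].

Orient L₁ and L₂, and let θ be the trivial representation. Put

ε(x) = σ(x)σ(θ),  Z(x) = T_xL₁ ∩ T_xL₂.

The sign ε does not depend on the chosen orientations.

## 3. Extremal base points and weights

For a closed subgroup H ⊂ Γ, a path in the fixed set R^H gives a path of pairs (TL₁, TL₂), and hence an index in RO(H).

**Lemma 1.** Loops in R^H have index zero.

*Proof.* Each H-isotypic summand of 𝔤 gives a loop E of orthogonal representations of π₁Y. By (M1), it suffices to show that the ordinary Maslov index attached to E vanishes. We may replace E by E^{⊕4} = (E ⊗ ℂ)^{⊕2}, which is a loop of SU(N) representations.

Take this loop piecewise smooth. It bounds a disc in each of the spaces Hom(π₁Y^i, SU(N)) ≅ SU(N)^g. The two discs form a sphere in Hom(π₁Σ, SU(N)), and the i-th Lagrangian subspace extends over the i-th disc. So the index is ±2c₁ of the symplectic bundle of (M1), evaluated on the sphere.

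By (M3), c₁ is a multiple of [ω]. The form ω vanishes on both discs. ∎

We can therefore write μ(x, x′) ∈ RO(H) for points x, x′ in the same component c of R^H. When x′ is near x, μ(x, x′) is a difference of two subrepresentations of 𝔤^g. Since c is compact and locally path connected, μ(x, ·) takes finitely many values.

Following [BHK1], define

* a = min_{x′∈c} μ(x, x′),
* b = max_{x′∈c} (μ(x, x′) + Z(x′)) − 𝔤/𝔥,
* m(H, x) = ⌊(a + b)/2⌋.

The minimum, maximum and floor are taken separately in the multiplicity of each irreducible representation of H. By additivity,

m(H, x) = μ(x, x′) + m(H, x′).  (2)

**Proposition 2.** There is a unique function w(H, x, V) ∈ U(Γ), defined for closed H ⊂ Γ, x ∈ R^H and V ∈ RO(H), with the following properties.

* **(W1)** w is invariant under conjugation of the triple.
* **(W2)** w(H, x, μ(x, x′) + V) = w(H, x′, V) for x, x′ in one component of R^H.
* **(W3)** Let w_{H,x,V}: U(H) → U(Γ) be the linear map [H/J] ↦ w(J, x, V|_J). Then w_{H,x,V}(s(W)) = w(H, x, V + W) for all W ∈ RO(H).
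* **(W4)** For m = m(H, x), we have w(H, x, m) = ε(x)(−1)^{dim m}[Γ/H].

*Proof.* Use induction on H, which the descending chain condition permits. Suppose w is defined for all proper subgroups of H, and put m = m(H, x). Define a linear map φ: U(H) → U(Γ) by

φ([H/H]) = ε(x)(−1)^{dim m}[Γ/H],  φ([H/J]) = w(J, x, m|_J) for J ≠ H.

Properties (W3) and (W4) force the definition

w(H, x, V) = φ(s(V − m)).  (3)

This definition satisfies (W1) and (W4). By (2), and by (W2) for proper subgroups, φ is the same for x and x′. This gives (W2) for H.

For (W3), we claim that w_{H,x,V}(v) = φ(s(V − m)v) for all v ∈ U(H). For v = [H/H], this is (3). For v = [H/J] with J ≠ H, formula (1) and property (W3) for J give

φ(s(V − m)[H/J]) = w_{J,x,m|_J}(s((V − m)|_J)) = w(J, x, V|_J).

This proves the claim. Taking v = s(W) gives (W3). ∎

Note that the base points m(H, x) need not be compatible with restriction to subgroups.

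## 4. Proof of Theorem A

### 4.1 Perturbations

Fix an equivariant Weinstein neighbourhood of L₂. The usual construction, by an exponential map and Moser's method, makes it real analytic. For a C²-small invariant function p on L₂, let L₂^p be the graph of dp. Since L₂ is simply connected, every C¹-close invariant Lagrangian has this form.

Call p *nondegenerate* if T_yL₁ ∩ T_yL₂^p = T_y(Γy) at every intersection point y. The intersection is then a finite union of orbits.

Embed G^g in a representation of Γ and choose generators for the invariant polynomials. Let 𝒫 be the finite-dimensional space of polynomials of degree at most two in these generators. By Schwarz's theorem [Sc], every smooth invariant function is a smooth function of the generators. Hence 𝒫 realizes the 2-jet of every invariant function at every point of L₂.

**Lemma 3.** For any small p₀, the function p₀ + p is nondegenerate for a residual set of small p ∈ 𝒫.

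*Proof.* There are finitely many orbit types, so fix one, H. Let S be the quotient by N(H) of the set of points of L₂ with stabilizer exactly H.

The moment map is locally constant on an invariant Lagrangian, and so it is zero there because Γ is semisimple. Thus the H-fixed part of L₁ descends to a Lagrangian L̄₁ ⊂ T\*S. The map (p, z) ↦ d(p₀ + p)(z) is a submersion from 𝒫 × S to T\*S. The preimage 𝒵 of L̄₁ is therefore a manifold of dimension dim 𝒫.

The degenerate pairs (p, z) form a closed subset of 𝒵. This subset has empty interior. To see this, let q ∈ 𝒫 have the 2-jet at z of the squared distance to the orbit of z. Then (p + tq, z) lies in 𝒵. It is nondegenerate for small t ≠ 0, because the Hessian of q is positive definite modulo the orbit.

The critical values of 𝒵 → 𝒫 form a meagre set by Sard's theorem. Away from its critical points this map is a local diffeomorphism. So the image of the degenerate set is meagre. ∎

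### 4.2 Definition

Let 𝒯 be the Γ-manifold of triples (y, ℓ₁, ℓ₂), where y ∈ M and the ℓ_i are Lagrangians in T_yM. An intersection point y gives a point ŷ = (y, T_yL₁, T_yL₂^p) of 𝒯. In particular, R embeds in 𝒯.

The compact real algebraic Γ-set R is an equivariant neighbourhood retract. So it has an invariant neighbourhood 𝒩 ⊂ 𝒯 that deforms into R, equivariantly, within 𝒯 and rel R.

Let p be small and nondegenerate. For y ∈ L₁ ∩ L₂^p, choose a Γ_y-fixed path β in 𝒩 from some x ∈ R to ŷ. Define

wt(y) = w(Γ_y, x, μ(β)),  **Λ_G(Y) = Σ_{[y]} wt(y).**

Two choices of β differ by a path homotopic to one in R^{Γ_y}. By (W2) they give the same weight.

The following charts show that such paths exist. Let x ∈ R and H = Γ_x. Choose an equivariant Weinstein neighbourhood of L₁ whose fibre at x is transverse to L₂. Over a small tube Γ ×_H B around the orbit of x, the Lagrangian L₂^p is the graph of a closed invariant 1-form. This form vanishes along orbits, since the moment map is zero. It is therefore df_p for an H-invariant function f_p on the ball B.

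Intersection orbits in the chart correspond to critical H-orbits of f_p. Let y ∈ B be critical. Move along the segment from 0 to y using the Hessian of f₀, and then interpolate linearly to the Hessian of f_p. For B and p small, this path lies in 𝒩. It gives

wt(y) = w(H_y, x, V_y − V₀|_{H_y}),  (4)

where V_y is the negative eigenspace for f_p at y, and V₀ is the one for f₀ at 0. Finitely many such charts cover R. The construction also shows that the choice of 𝒩 is irrelevant for small p.

### 4.3 Invariance

By (4) and (W3), the total weight in one chart is

w_{H,x,−V₀}(deg f_p).

By (D), this total is unchanged when p is modified in a compact part of the chart.

Now let p′ and p″ be small and nondegenerate. An invariant partition of unity gives a finite sequence p′ = p₀, …, p_N = p″ of small functions. Each difference p_{j+1} − p_j is supported in one chart or away from R.

By Lemma 3, we can add one tiny q ∈ 𝒫 to all the p_j and make them all nondegenerate. This does not change the two end sums, because nondegenerate orbits persist with their stabilizers and negative eigenspaces. Consecutive sums agree, so Λ_G does not depend on p.

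After a stabilization, use the Lagrangians L₁ × G × 1 and L₂^p × 1 × G. By (M2), the intersection points are unchanged, and every pair of tangent spaces acquires the same transverse summand. Thus μ, Z, ε and w are unchanged. The Reidemeister–Singer theorem shows that Λ_G(Y) is an invariant of Y.

### 4.4 The three properties

(1) For the trivial group, s(V) = (−1)^{dim V}. An irreducible y therefore has weight ε(y)[Γ/1], where ε(y) = σ(ŷ)σ(θ) is its normalized intersection sign.

(2) Suppose R is nondegenerate, and let H = Γ_x. The component of x in R^H lies in the orbit of x. On it, μ = 0 and Z ≅ 𝔤/𝔥. Hence m(H, x) = 0 and wt(x) = ε(x)[Γ/H].

(3) On a homology sphere, θ is nondegenerate and has weight [Γ/Γ]. For SU(2) it is the only reducible, so the count is Casson's.

For SU(3), we use Bai's comparison [Bai, §4 and Theorems 1.1, 1.2]. A small equivariant Hamiltonian perturbation corresponds to a small holonomy perturbation with the same nondegenerate orbits. The equivariant Maslov indices of these orbits agree with the corresponding spectral flows. In particular, the two counts of irreducibles agree.

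A nontrivial reducible has stabilizer a circle H, which acts on 𝔤 with weights 0 and ±1. Near a component of R^H, let I be the multiplicity of the weight-one representation ℂ in the relative Maslov index. Let I′ be the corresponding relative Morse index defined by spectral flow. Let ν(x) be the multiplicity of ℂ in H¹(Y; 𝔤_x) = Z(x) − 𝔤/𝔥.

By Bai's theorem, I − I′ is constant on the nondegenerate perturbed orbits near this component. It takes the same value at each flat point x. Indeed, for y near x, both I(y) − I(x) and I′(y) − I′(x) lie in [0, ν(x)]. The first attains both endpoints, as one sees by perturbing with plus or minus a small multiple of the squared distance to Γx.

So the extremal connections of [BHK1] realize our a and b in the multiplicity of ℂ. The midpoint m₁ is an integer by [BHK1, Proposition 3], and their correction term at y is ±ε(y)(m₁ − I(y)). Ours is ε(y)(m₁ − I(y)), by (3) and the identity s(jℂ) = 1 − j[H/1].

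The overall sign depends on spectral flow conventions. Only one choice makes the total invariant under the bifurcation t|z|² + |z|⁴, so the two formulas agree. ∎

## 5. Surgery: the weights are bounded

Let r = rank G. Constants from now on may depend on K and G, but not on k.

Choose a Seifert surface F for K such that the complement Y² of Y¹ = F × I is a handlebody [AM]. Let g = b₁(F) ≥ 4. For a ∈ Hom(π₁F, G) = G^g, write ∂a for its value on ∂F. Then

X = {(a, b) : ∂a = ∂b},  L₂ = {(i₊z, i₋z) : z ∈ G^g},

where i_± are induced by the two push-offs of F. Write λ = ∂a = ∂b.

The manifold Y_k is obtained by regluing with the k-th power of the Dehn twist along K. So M, L₂ and 𝒫 stay fixed, while

L₁^k = {(a, λ^k a λ^{−k})},  R_k = L₁^k ∩ L₂.

The opposite twisting convention replaces k by −k, which affects only κ_n.

A representation of the knot exterior is a pair (z, u) with i₋z = u(i₊z)u^{−1}. Here u is the meridian and λ is the longitude. The space R_k is the locus u = λ^k.

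**Lemma 4.** For all but finitely many k, the longitude λ lies in finitely many conjugacy classes on R_k.

*Proof.* Let 𝓘 ⊂ T × T be the semialgebraic set of pairs (u, λ) that extend over the exterior. Let T_k = {u = λ^k}. We must show that 𝓘 ∩ T_k is finite. Give 𝔱 ⊕ 𝔱 the symplectic form ⟨x, y′⟩ − ⟨x′, y⟩.

Partition 𝓘 into finitely many connected Nash manifolds, over each of which the extension can be chosen smoothly. Their tangent vectors come from cocycles on the exterior. The cup product of two such cocycles vanishes on the boundary torus, so each piece is isotropic.

The Zariski closure A of a piece in (T × T)_ℂ is therefore an isotropic variety, and dim A ≤ r. Every subvariety of A is also isotropic [CG, Proposition 1.3.30].

Suppose A ∩ (T_k)_ℂ has a component W of positive dimension. The expected dimension is at most zero, so W is atypical. We apply the weak CIT theorem [Ki, Theorem 4.6], which for tori goes back to Zilber. It gives a finite set of algebraic subgroups, depending only on A, such that W lies in a coset cB of one of them and

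dim W = dim(A ∩ cB) + dim((T_k)_ℂ ∩ cB) − dim B.  (5)

The Lie algebra of B is the complexification of a real subspace 𝔟 ⊂ 𝔱 ⊕ 𝔱. Let 𝔫 be the radical of the symplectic form on 𝔟. An isotropic subspace of 𝔟 has dimension at most (dim 𝔟 + dim 𝔫)/2. This bounds the first term on the right of (5).

Suppose 𝔫 ∩ Lie T_k = 0. Then 𝔫 ⊕ (𝔟 ∩ Lie T_k) is isotropic, so the second term is at most (dim 𝔟 − dim 𝔫)/2. Now (5) gives dim W ≤ 0, a contradiction.

Hence 𝔫 contains a vector (ky_k, y_k) with y_k ≠ 0. For two such values k ≠ k′, isotropy of 𝔫 gives (k − k′)⟨y_k, y_{k′}⟩ = 0. The vectors y_k are thus mutually orthogonal in 𝔱. Each B therefore accounts for at most r values of k. ∎

From now on, |k| is large enough for Lemma 4 to hold.

**Lemma 5.** For each H, the base points m(H, x), taken over all k and all x ∈ R_k^H, form a finite subset of RO(H).

*Proof.* For (u₀, λ₀) ∈ T × T, let S be the set of H-fixed representations (z, u) of the exterior for which (u, λ) is conjugate to (u₀, λ₀). By Lemma 4, every component of R_k^H is a component of some S with u₀ = λ₀^k.

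On this S, the derivative of λ ↦ λ^k is P(Ad λ) in the right trivialization. Here P is the remainder of (t^k − 1)/(t − 1) modulo the characteristic polynomial of Ad λ₀, so deg P < dim G. Hence dim(TL₁^k ∩ TL₂) is a semialgebraic function of z, u and the coefficients of P.

The sets S, partitioned by this dimension, therefore belong to one semialgebraic family with parameters (u₀, λ₀, P). By Hardt's triviality theorem, the family has finitely many topological types. So any two points in a component are joined by a bounded number of arcs, with the dimension constant on the interior of each arc.

The interior of such an arc contributes nothing to μ. Each end contributes a difference of two subrepresentations of 𝔤^g. Thus μ(x, x′) ranges over a finite set that is independent of k, and so do a, b and m. ∎

**Proposition 6.** There is a finite subset of U(Γ) that contains wt(y) for all k, all sufficiently small nondegenerate p, and all y ∈ L₁^k ∩ L₂^p.

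*Proof.* We claim that, for fixed H and V, the weight w(H, x, V) takes finitely many values as k and x vary. This follows by induction on H. By Lemma 5, formula (3) involves only finitely many m, and hence only finitely many pairs (J, m|_J) with J ≠ H.

In (4), the group H_y has one of the finitely many orbit types of G^g. The index there is a difference of two subrepresentations of 𝔤^g. So, up to conjugacy, only finitely many pairs (H, V) occur. ∎

## 6. Surgery: counting the orbits

The perturbation must shrink as k grows, so we need estimates that are uniform in p. We take p in a small closed ball of 𝒫. All the families below are then definable in the o-minimal structure ℝ_an. In a definable family, the number of connected components of a fibre is uniformly bounded [vdD].

Let Π = ker(exp: 𝔱 → T), and let □ be a half-open fundamental parallelepiped for Π. Each y ∈ X determines a unique ξ(y) in the closed alcove such that λ is conjugate to exp ξ.

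**Lemma 7.** For nondegenerate p, the intersection L₁^k ∩ L₂^p has O(|k|^r) orbits. Only O(|k|^{r−1}) of them have ξ on a given hyperplane.

*Proof.* For k ∈ ℝ and η ∈ 𝔱, consider the points of L₂^p that are conjugate to some (a, tat^{−1}) with

∂a = exp ξ,  kξ − η ∈ □,  t = exp(kξ − η),

where ξ lies in the closed alcove. The exponential is used only on bounded sets. So these sets form a definable family with parameters (k, η, p), and they have boundedly many components.

For integer k, the sets with η ∈ Π partition L₁^k ∩ L₂^p, and their components are orbits. Only O(|k|^r) lattice points η can occur. If ξ is confined to a hyperplane, only O(|k|^{r−1}) can occur. ∎

Proposition 6 and Lemma 7 prove Theorem B(1).

Now take G = SU(n), so r = n − 1. By the same two results, the orbits whose ξ lies in no chamber contribute O(|k|^{r−1}). If ξ lies in a chamber, then a and b are both irreducible, because a product of commutators has determinant 1 on any invariant subspace. It remains to count these orbits with signs.

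We write ≐ for equality up to a sign that depends only on n and g. We orient all manifolds from fixed orientations of G and T, using the preimage and quotient conventions in the same way for every chamber. The irreducible part of X/Γ is connected, so on it this orientation agrees with the symplectic one up to a single sign.

Choose a free basis of π₁Y² whose homology classes are Alexander dual to the basis of H₁(F). The two push-offs then have matrices S and S^T on homology, where S is the Seifert matrix. Since det(S − S^T) = 1, we have σ(θ) ≐ 1 for all k. Thus ε(y) ≐ the intersection sign in X/Γ.

Fix a chamber C, and let 𝓜 be the part of X/Γ over C. Let L̄₂^p ⊂ 𝓜 be the image of L₂^p. Put

𝒬 = {a : ∂a ∈ exp C}/T.

This fibres properly over C, with fibres M_ξ. For a regular value ξ of L̄₂ → C, put

L_ξ = {z : λ(z) = exp ξ}/T.

This is a closed oriented manifold of dimension dim M_ξ. Let N_C be the coincidence number of the two maps i_±: L_ξ → M_ξ.

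**Proposition 8.** The signed count of orbits over C is ≐ n N_C vol(C) k^r + O(|k|^{r−1}).

*Proof.* Define e: T × 𝒬 → 𝓜 by e(t, a) = (a, tat^{−1}). By Lemma 3 and Sard's theorem, we can choose p so that it is nondegenerate and e is transverse to L̄₂^p. Then Z_p = e^{−1}(L̄₂^p) is an oriented r-manifold, and ξ: Z_p → C is proper.

*Step 1: the degree of ξ.* This degree is the intersection number of L̄₂^p with the compact cycle e(T × M_ξ). It can be computed at p = 0, inside the level set 𝓜_ξ.

The map 𝓜_ξ → M_ξ × M_ξ is a principal T/Z(G)-bundle. The map e covers the preimage of the diagonal n times. So the degree is ≐ nN_C.

*Step 2: a lattice sum.* The map e carries the graph {t = exp kξ} diffeomorphically onto the image of L₁^k in 𝓜. The count we want is therefore ≐ the signed number of solutions of exp(kξ)t^{−1} = 1 on Z_p.

Write t = exp s with s ∈ □. For δ ∈ [−1, 1], define an r-form on Z_p by

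Ω_δ = vol(dξ − δ t^{−1}dt).

For ζ ∈ 𝔱, let d_δ(ζ) count the points where ξ − δs = ζ and Ω_δ ≠ 0, each with the sign of Ω_δ. These points are isolated, and they form a definable family in (ζ, δ, p). Hence their number is uniformly bounded, and d_δ(ζ) is a definable function with uniformly bounded support.

With δ = 1/k, the signed number of solutions is

(sign k)^r Σ_{ζ∈δΠ} d_δ(ζ).

By o-minimality, d_δ has boundedly many jumps on each line parallel to a basis vector of Π. Replace the sum by an integral, one coordinate at a time. This gives

k^r ∫ d_δ + O(|k|^{r−1}) = k^r ∫_{Z_p} Ω_δ + O(|k|^{r−1}),

where the equality is the area formula.

*Step 3: removing δ.* The area formula also bounds ∫|Ω_δ| uniformly in δ and p. So ∫Ω_δ is a polynomial in δ of degree at most r that is uniformly bounded on [−1, 1]. Its coefficients are therefore uniformly bounded, and

∫Ω_{1/k} = ∫Ω₀ + O(1/|k|).

By Step 1, ∫Ω₀ ≐ nN_C vol(C). ∎

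## 7. The leading coefficient

**Proposition 9.** N_C ≐ Q_C(1, c₂, …, c_{2n−2}).

For fibred knots this is (L). Frohman and Nicas [FN] treated general knots when the longitude is central.

*Proof.* More generally, consider any two homomorphisms from π₁F to a free group of rank g that agree on ∂F. Let S_± be their matrices on homology. We first show that the coincidence number is a polynomial in (S₊, S₋).

Let M̃ = {a : ∂a = exp ξ}, so that H\*(M_ξ; ℚ) = H\*_T(M̃; ℚ). Cap F with a disc, and use the path exp(sξ) to extend the universal T-equivariant flat bundle over the disc.

For 2 ≤ j ≤ n, slant the j-th Chern class of this bundle with the basis of H₁(F) and with the fundamental class. This gives a vector b_j of g odd classes, and an even class f_j. These classes and H\*(BT) generate H\*(M_ξ; ℚ), by the parabolic version of the Atiyah–Bott theorem [BR].

Let β_j be the analogous vector of odd classes on the space G^g of points z. On L_ξ we have

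i_±\* b_j = S_± β_j,  i₊\* f_j = i₋\* f_j.

For the second equality, attach a 2-cell to a wedge of g circles along the word λ. Both homomorphisms induce maps from the capped surface to this complex. Both maps send the fundamental class to the class of the 2-cell.

Embed L_ξ in the closed manifold 𝓑 = (G^g × M̃)/T as the locus i₊z = a. We compute its Poincaré dual.

The T-equivariant class of the point 1 ∈ G is, up to sign, the product of the n − 1 odd generators. To check this, restrict to T, which is injective on H\*_T(G; ℚ). The generators become the differentials of the elementary symmetric functions. Their product is the product of the positive roots times the point class of T, as required.

The Poincaré dual of L_ξ in 𝓑 is therefore

≐ ∏_{j=2}^n ∏_{l=1}^g (S₊β_j − b_j)_l.

Write the class of the diagonal of M_ξ as a fixed polynomial in the generators. Pull it back by the formulas above, multiply by this dual, and integrate over 𝓑. The result expresses the coincidence number as a polynomial Ψ(S₊, S₋), defined for all real matrices.

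Integration over the fibre G^g extracts the coefficient of the product of all the entries of all the β_j. The substitution β_j ↦ Aβ_j therefore gives

Ψ(S₊A, S₋A) = (det A)^{n−1} Ψ(S₊, S₋).  (6)

Every integral symplectic matrix Φ is induced by a diffeomorphism of F rel boundary. Its coincidence number with the identity is its Lefschetz number. So (L) gives

Ψ(I, Φ) ≐ Q_C[t^{−g/2} det(t − Φ)],

where the bracket means evaluation on the coefficients c_{2i}. Integral symplectic matrices are Zariski dense, so this holds for all real symplectic Φ.

Now let S be a real matrix such that S − S^T is the intersection form. If S is invertible, then Φ = S^T S^{−1} is symplectic. By (6) and the homogeneity of Q_C,

Ψ(S, S^T) ≐ Q_C[t^{−g/2} det(tS − S^T)].

Both sides are polynomials on an affine space in which the invertible matrices are dense. So the identity holds for all such S. For a Seifert matrix, the expression in the bracket is the Conway-normalized Alexander polynomial. ∎

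**End of the proof of Theorem B.** Sum Propositions 8 and 9 over the chambers. This gives the formula in (2), with a sign that might still depend on g.

For (3), take a diffeomorphism with Φ = −I. It fixes H\*(BT) and the f_j, and it negates the b_j. It therefore acts on H\*(M_ξ) by (−1)^{deg}, and its Lefschetz number is the total Betti number of M_ξ. This is positive, since every element of SU(n) is a commutator.

All the Q_C are thus positive at one common point, and P_n ≠ 0. Since P_n is homogeneous, P_n(1, ·) ≠ 0. Every integer sequence c₂, …, c_{2n−2} is realized by a knot in S³, which proves (3).

A knot with P_n ≠ 0 has Seifert surfaces with handlebody complement in every sufficiently large genus. So the sign in (2) is independent of g for large g. This proves (2).

For (4), let n = 3. There are two chambers, of total volume 1/6. Each has a vertex at a nontrivial central element. Near that vertex, M_ξ is a flag bundle over the moduli space of stable bundles of rank 3 and degree ±1 with fixed determinant. The fibre contributes a factor of 6.

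The Lefschetz polynomial of the base is given by the Atiyah–Bott recursion [AB, Fr]:

t^{4g} · [D(t³)D(t⁵) − (t + t^{−1})² D(t)D(t³) + (t² + 1 + t^{−2}) D(t)²] / [(1 − t²)(1 − t⁴)²(1 − t⁶)].

Its value at t = 1 is 2c₀c₄ + c₂². Hence

P₃(1, c₂, c₄) = 3 · (1/6) · 6 · (2c₄ + c₂²) = 6c₄ + 3c₂².

Finally, κ₃ = 1, because τ(Σ(2, 3, 6k ± 1)) = 3k² ± k by [BHK1]. ∎

**A check.** The torus knots T(2,5), T(2,7) and T(2,9) have (c₂, c₄) = (3, 1), (6, 5) and (10, 15). The formula gives leading coefficients 33, 138 and 390. These are the values tabulated in [BHK1].
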